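\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{Short $k$-Free Exponential Sums and the Determinant Method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the order of magnitude of every moment of the exponential sum over the $k$-free integers in $(N-K,N]$ for $K\ge N^{1/4+\eps}$, and in still shorter intervals when $k\ge3$ or the moment is supercritical. This reduces the exponents of Doyle by a factor of about two or more. It includes the critical moment, whose order was not known even for $K=N$. The main ingredient is a new bound for the number of integers in a short interval having a large $k$th power divisor. The same bound shows that gaps between squarefree numbers up to $N$ are $O(N^{0.1465})$; the previous exponent was slightly below $1/5$.
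\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $k\ge2$, and write $\mu_k$ for the characteristic function of the $k$-free numbers. With $e(\alpha)=e^{2\pi i\alpha}$, we put
\[
S_k(\alpha;K)=\sum_{N-K<n\le N}\mu_k(n)e(n\alpha),\qquad I_s=\int_0^1|S_k(\alpha;K)|^s\dd\alpha
\]
for $1\le K\le N$ and $s>0$. The problem studied here is to find how small $K$ may be taken in the estimate
\begin{equation}\label{expected}
I_s\asymp\cM_s(K),\qquad\text{where}\qquad
\cM_s(K)=\begin{cases}
K^{\frac s{k+1}}&\text{if }s<1+\frac1k,\\
K^{\frac1k}\log K&\text{if }s=1+\frac1k,\\
K^{s-1}&\text{if }s>1+\frac1k.
\end{cases}
\end{equation}
For $K=N$, the case $s=1$ is a theorem of Balog and Ruzsa \cite{BR}, which sharpened bounds of Br\"udern, Granville, Perelli, Vaughan and Wooley \cite{BGPVW}. Keil \cite{Keil} extended it to every $s\ne1+\frac1k$.

For such $s$, following Doyle \cite{Doyle}, let $\theta_{k,s}$ be the infimum of those $\theta$ for which \eqref{expected} holds uniformly in $N^\theta\le K\le N$ when $N$ is large. Sun \cite{Sun} gave the first bounds for $\theta_{k,1}$, all of them larger than $\frac12$. Doyle proved that $\theta_{k,s}\le\delta_k/\gamma$, where $\delta_2=\frac{105}{317}$, each $\delta_k$ is slightly smaller than $\frac1{k+1}$, and
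\begin{equation}\label{gamma}
\gamma=\gamma(k,s)=\begin{cases}
\frac2{k+1}&\text{if }s\le1+\frac1k,\\
2-\frac2s&\text{if }1+\frac1k<s<2,\\
1&\text{if }s\ge2.
\end{cases}
\end{equation}
More is known for $s=2$, since $I_2$ is the number of $k$-free integers in the interval. Filaseta and Trifonov \cite{FT92,FT96} obtained $\theta_{k,2}\le\frac1{2k+1}$, and Pandey \cite{P24,P26} obtained $\theta_{2,2}\le\frac15-\frac2{90935}$. Our main theorem improves all of these bounds.

\begin{theorem}\label{main}
For $k\ge2$ and $s>0$ with $s\ne1+\frac1k$, we have
\[
\theta_{k,s}\le\begin{cases}
\frac12\Big(1-\sqrt{\frac{k-1}{2k}}\Big)&\text{if }s<1+\frac1k,\\[4pt]
\frac12\Big(1-\sqrt{1-\frac{s}{2k(s-1)}}\Big)&\text{if }1+\frac1k<s<2,\\[4pt]
\frac12\Big(1-\sqrt{1-\frac1k}\Big)&\text{if }s\ge2.
\end{cases}
\]
\end{theorem}

In each case the bound is the smaller root $\vartheta$ of $4k\gamma\vartheta(1-\vartheta)=1$, and it satisfies $\vartheta\le\frac1{3k\gamma}\le\frac14$. Some values, rounded up, are given below.

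\begin{center}
\begin{tabular}{ccccc}
\toprule
&\multicolumn{2}{c}{$\theta_{k,1}$}&\multicolumn{2}{c}{$\theta_{k,2}$}\\
$k$&\cite{Doyle}&Theorem \ref{main}&\cite{FT96,P26}&Theorem \ref{main}\\
\midrule
2&0.49685&0.25000&0.19998&0.14645\\
3&0.49542&0.21133&0.14286&0.09176\\
4&0.49491&0.19382&0.11112&0.06699\\
\bottomrule
\end{tabular}
\end{center}

The gain comes from a new estimate for the number of large $k$th power divisors,
\[
E(N,K)=\#\{(d,m)\in\N^2:\ d^k>K,\ N-K<d^km\le N\}.
\]

\begin{lemma}\label{key}
Let $K=N^\theta$ with $0\le\theta\le\frac12$. For every $\eps>0$ we have $E(N,K)\ll_{k,\eps}N^{\rho_k(\theta)+\eps}$, where
\[
\rho_k(\theta)=\frac1{4k(1-\theta)}\quad\big(0\le\theta\le\tfrac14\big),\qquad
\rho_k(\theta)=\frac{28\theta+1}{24k}\quad\big(\tfrac14\le\theta\le\tfrac12\big).
\]
\end{lemma}

The pairs $(d,m)$ are integer points close to the curve $x^ky=N$. We cut a neighbourhood of this curve into cells, in each of which the points lie on an auxiliary algebraic curve. This step is Heath-Brown's approximate form \cite{HB09,HB12} of the determinant method of Bombieri and Pila \cite{BP}; related uses are due to Huxley \cite{Hux} and Reuss \cite{Reuss}. The difficulty is that an auxiliary curve may carry many points. Our main observation, Lemma \ref{small}, is that the polynomial defining such a curve must then be very small on the whole cell. It therefore stays below $1$ in absolute value across many neighbouring cells, and every integer point in those cells lies on the same curve. Apart from conics and graphs of polynomials, which need an extra calculation, this leaves only $O(N^\eps)$ points per cell on average. The last step is in the spirit of the major arcs of Huxley and Sargos \cite{HS}.

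The passage from $E(N,K)$ to the moments is made by the following result. It plays the role of \cite[Theorem 1.3]{Doyle}, and it covers the critical exponent as well.

\begin{theorem}\label{transfer}
Let $k\ge2$, $s>0$ and $\eta>0$, and define $\gamma$ by \eqref{gamma}. If $N$ is sufficiently large, $N^\eta\le K\le N$ and $E(N,K)\le K^\gamma N^{-\eta}$, then \eqref{expected} holds.
\end{theorem}

For $s=2$, Lemma \ref{key} gives an asymptotic formula, and with it a new bound in the classical gap problem.

\begin{corollary}\label{gaps}
If $K=N^\theta$ with $0\le\theta\le\frac14$, then
\[
\sum_{N-K<n\le N}\mu_k(n)=\frac K{\zeta(k)}+O\big(N^{\frac1{4k(1-\theta)}+\eps}\big).
\]
Hence consecutive $k$-free numbers up to $N$ differ by $O\big(N^{\frac12(1-\sqrt{1-1/k})+\eps}\big)$. For squarefree numbers this is $O\big(N^{(2-\sqrt2)/4+\eps}\big)$.
\end{corollary}

We turn to the critical exponent $s=1+\frac1k$. For $K=N$, Keil \cite{Keil} placed $I_s$ between constant multiples of $N^{1/k}\log N$ and $N^{1/k}(\log N)^2$. Doyle lowered the exponent $2$ to $2-\frac1k$ in \cite{Doyle}, and showed in \cite{DoyleFF} that the lower bound is the true order in the function field analogue. We prove that this is so over the integers.

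\begin{theorem}\label{critical}
Let $k\ge2$ and $\eps>0$. If $N$ is large and $N^{\frac12(1-\sqrt{(k-1)/(2k)})+\eps}\le K\le N$, then
\[
\int_0^1|S_k(\alpha;K)|^{1+\frac1k}\dd\alpha\asymp K^{\frac1k}\log K.
\]
\end{theorem}

As in \cite{BR,Sun,Doyle}, there is an application to the M\"obius function. The following bound was obtained in \cite{Doyle} with the exponent $0.49685$ in place of $\frac14$.

\begin{corollary}
If $N$ is large and $N^{\frac14+\eps}\le K\le N$, then
\[
\int_0^1\bigg|\sum_{N-K<n\le N}\mu(n)e(n\alpha)\bigg|\dd\alpha\gg K^{\frac16}.
\]
\end{corollary}

\begin{proof}
We use the argument of Balog and Ruzsa \cite{BR}. If $f$ denotes the sum inside the integral, then $f*f=S_2(\,\cdot\,;K)$. Thus $\|f\|_1^2\ge\|f*f\|_1\gg K^{1/3}$ by Theorem \ref{main}.
\end{proof}

One expects that $\theta_{k,s}=0$. We do not prove this, and we comment on the obstacle at the end of the paper.

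Standard tools and two mean square estimates are collected in \S2. Theorem \ref{transfer} is proved for $s\le1+\frac1k$ in \S3, and for larger $s$ in \S4. In \S5 we prove Lemma \ref{key} and then deduce Theorems \ref{main} and \ref{critical} and Corollary \ref{gaps}. The proof of Lemma \ref{key} uses nothing from the earlier sections except Lemmata \ref{bezout}--\ref{turan}.

Implied constants may depend on $k$, $s$, $\eps$ and $\eta$, and $N$ is always large in terms of these. We write $\|\alpha\|$ for the distance from $\alpha$ to the nearest integer, and $\|f\|_s$ for the norm in $L^s(\R/\Z)$. Lebesgue measure is denoted by $|U|$ or $\meas U$, and $(d_1,d_2)$ and $[d_1,d_2]$ denote the greatest common divisor and least common multiple when the context is arithmetic.

\section{Tools and Preliminary Lemmata}

We begin with two classical theorems. The first is M.~Riesz's theorem on partial sums of Fourier series; see \cite[Chapter VII]{Zyg}.

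\begin{lemma}\label{riesz}
Let $1<s<\infty$. For every trigonometric polynomial $f(\alpha)=\sum a_ne(n\alpha)$ and every interval $U$, we have $\big\|\sum_{n\in U}a_ne(n\alpha)\big\|_s\ll_s\|f\|_s$.
\end{lemma}

\begin{lemma}[B\'ezout]\label{bezout}
Coprime polynomials $F,G\in\Q[x,y]$ have at most $\deg F\deg G$ common zeros.
\end{lemma}

We also need two inequalities for polynomials of bounded degree.

\begin{lemma}\label{product}
Let $f,g$ be real polynomials of degree at most $C$ in at most $C$ variables, and let $\mathcal B$ be a product of bounded intervals of positive length. Then
\[
\sup_{\mathcal B}|fg|\gg_C\sup_{\mathcal B}|f|\,\sup_{\mathcal B}|g|.
\]
If $f,g$ are nonzero and have integer coefficients, then the largest coefficient of $f$ is at most $O_C(1)$ times the largest coefficient of $fg$, in absolute value.
\end{lemma}

\begin{proof}
After an affine change of variables, $\mathcal B$ is the unit cube. The pairs with $\sup|f|=\sup|g|=1$ form a compact set, on which $\sup|fg|$ is continuous and positive. This proves the first claim. The second follows because the supremum on the unit cube and the largest coefficient are equivalent norms.
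\end{proof}

The next lemma is a special case of the Tur\'an--Nazarov inequality \cite{Naz}. What matters is that the exponent is governed by the number of terms.

\begin{lemma}\label{turan}
Let $f(x)=\sum_{i=0}^tc_ix^{e_i}$, where the $e_i$ are distinct integers with $|e_i|\le C$. Let $D>0$, let $J\subseteq[D,2D]$ be an interval, and let $U\subseteq J$ have positive measure. Then
\[
\sup_J|f|\ll_C(|J|/|U|)^t\sup_U|f|.
\]
\end{lemma}

\begin{proof}
We may suppose that $D=1$ and, on multiplying by a bounded power of $x$, that all $e_i\ge0$. Choose $x_0,\dots,x_t\in U$ at mutual distances at least $|U|/(2t+2)$. The determinant $\det(x_l^{e_i})$ is, up to sign, the Vandermonde determinant times a Schur polynomial. The latter is nonzero and has nonnegative integer coefficients, so it is $\asymp_C1$ on $[1,2]^{t+1}$. By Cramer's rule, for $x\in J$,
\[
|f(x)|\ll_C\sum_{l=0}^t|f(x_l)|\prod_{l'\ne l}\frac{|x-x_{l'}|}{|x_l-x_{l'}|}.\qedhere
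\]
\end{proof}

We now set up the decomposition of $S_k$ used in \cite{BR,Keil,Doyle}. Put
\[
Y=K^{\frac1{k+1}},\qquad c_n(y,z)=\sum_{\substack{y<d\le z\\ d^k\mid n}}\mu(d).
\]
Since $\mu_k(n)=c_n(0,\infty)$ for $n\ge1$, we have $S_k=h+H$, where
\[
h(\alpha)=\sum_{N-K<n\le N}c_n(0,Y)e(n\alpha),\qquad H(\alpha)=\sum_{N-K<n\le N}c_n(Y,\infty)e(n\alpha).
\]

\begin{lemma}\label{meansquare}
If $1\le y\le Y$ and $U$ is an interval of length $O(K)$, then $\sum_{n\in U}c_n(y,Y)^2\ll Ky^{1-k}$. Moreover,
\[
\|H\|_2^2\ll Y^2+N^\eps E(N,K).
\]
\end{lemma}

\begin{proof}
Sorting by $g=(d_1,d_2)$, we find for $y\ge1$ that
\begin{equation}\label{lcm}
\sum_{d_1,d_2>y}\frac1{[d_1,d_2]^k}\le\sum_{g\ge1}\frac1{g^k}\bigg(\sum_{l>y/g}\frac1{l^k}\bigg)^2
\ll y^{2-2k}\sum_{g\le y}g^{k-2}+\sum_{g>y}g^{-k}\ll y^{1-k}.
\end{equation}
On expanding the square, the first sum in the lemma is therefore
\[
\ll\sum_{y<d_1,d_2\le Y}\big(K[d_1,d_2]^{-k}+1\big)\ll Ky^{1-k}+Y^2,
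\]
and $Y^2=KY^{1-k}\le Ky^{1-k}$.

By Parseval's identity, $\|H\|_2^2$ is at most the number of triples $(d_1,d_2,n)$ with $d_1,d_2>Y$, $N-K<n\le N$ and $d^k\mid n$, where $d=[d_1,d_2]$. A pair with $d^k\le K$ gives at most $2K/d^k$ values of $n$, so these pairs contribute $O(Y^2)$ by \eqref{lcm}. Each $d\le N^{1/k}$ arises from $O(N^\eps)$ pairs, so the others contribute $O(N^\eps E(N,K))$.
\end{proof}

Finally we introduce smooth weights. Given a fixed smooth function $W:\R\to[0,1]$ of compact support, put $w(n)=W((n-N)/K)$ and
\[
\Psi(\alpha)=\sum_{n\in\Z}w(n)e(n\alpha),\qquad h_W(\alpha)=\sum_{n\in\Z}w(n)c_n(0,Y)e(n\alpha).
\]
Two summations by parts give
\begin{equation}\label{psi}
\Psi(\alpha)\ll K(1+K\|\alpha\|)^{-2},\qquad\text{whence}\qquad\|\Psi\|_1\ll1.
\end{equation}
Detecting the condition $d^k\mid n$ by additive characters, we also have
\begin{equation}\label{expand}
\sum_{n\in\Z}w(n)c_n(0,y)e(n\alpha)=\sum_{d\le y}\frac{\mu(d)}{d^k}\sum_{j=1}^{d^k}\Psi\Big(\alpha-\frac j{d^k}\Big).
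\end{equation}

\section{Subcritical and Critical Moments}

We shall show that, after smoothing, our sums exceed $t$ on a set of measure about $K^{1/k}t^{-1-1/k}$, for $t$ roughly between $Y$ and $K$. All three cases of \eqref{expected} reflect this, since for fixed $c,C>0$ and large $K$,
\begin{equation}\label{integral}
K^{\frac1k}\int_{CY}^{cK}t^{s-2-\frac1k}\dd t\asymp\cM_s(K).
\end{equation}
The upper bound uses the usual splitting from real interpolation. Removing the smooth weight only at the end avoids any loss of logarithms.

\begin{lemma}\label{upper}
For every $s>1$ and large $K\le N$, we have $\|h\|_s^s\ll\cM_s(K)$.
\end{lemma}

\begin{proof}
Choose $W$ equal to $1$ on $[-1,0]$. By Lemma \ref{riesz}, it suffices to prove the bound for $h_W$. Let $Y\le t\le K$, and put $y=(K/t)^{1/k}$, so that $1\le y\le Y$. Write $h_W=f_1+f_2$ according to $c_n(0,Y)=c_n(0,y)+c_n(y,Y)$. Then $\|f_1\|_1\ll y$ by \eqref{psi} and \eqref{expand}, and $\|f_2\|_2^2\ll Ky^{1-k}=ty$ by Lemma \ref{meansquare}. Consequently
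\[
\meas\{|h_W|>t\}\ll\frac{\|f_1\|_1}t+\frac{\|f_2\|_2^2}{t^2}\ll\frac yt=K^{\frac1k}t^{-1-\frac1k}.
\]
Also $h_W(\alpha)\ll\sum_{d\le Y}(Kd^{-k}+1)\ll K$. Integrating the distribution function, we obtain
\[
\|h_W\|_s^s\ll Y^s+K^{\frac1k}\int_Y^Kt^{s-2-\frac1k}\dd t+K^{s-1}\ll\cM_s(K).\qedhere
\]
\end{proof}

For the lower bound we follow the plan of Balog and Ruzsa \cite{BR} and Sun \cite{Sun}, which is to show that most of the peaks in \eqref{expand} are not disturbed by the others. We carry it out at every height.

\begin{lemma}\label{lower}
Suppose that $K$ is large and $\|H\|_2\ll Y$. Then $I_s\gg\cM_s(K)$ for every $s\ge1$.
\end{lemma}

\begin{proof}
This time choose $W$ nonzero and supported in $(-1,0)$. Then $|\Psi(\beta)|\gg K$ for $|\beta|\le\frac1{10K}$. We have $S_k*\Psi=h_W+H*\Psi$, and \eqref{psi} gives
\begin{equation}\label{young}
\|S_k*\Psi\|_s^s\ll I_s,\qquad\|H*\Psi\|_2\ll Y.
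\end{equation}

For $\xi\in\Q/\Z$, let $q(\xi)$ be the least $q\in\N$ with $q^k\xi=0$. Then $d^k\xi=0$ if and only if $q(\xi)\mid d$. Thus \eqref{expand} becomes
\[
h_W(\alpha)=\sum_{q(\xi)\le Y}g(q(\xi))\Psi(\alpha-\xi),\qquad
g(q)=\frac{\mu(q)}{q^k}\sum_{\substack{l\le Y/q\\(l,q)=1}}\frac{\mu(l)}{l^k}.
\]
The last sum lies between $2-\zeta(2)$ and $\zeta(2)$, so $|g(q)|\asymp\mu^2(q)q^{-k}$.

Let $c>0$ be a small constant, let $1\le Q\le cY$, and let $\Xi$ consist of those $\xi$ for which $q(\xi)$ is squarefree and at most $Q$. A squarefree $q$ accounts for $\prod_{p\mid q}(p^k-1)\ge q^k/\zeta(k)$ values of $\xi$, so $\#\Xi\gg Q^{k+1}$. For $\xi\in\Xi$ put
\[
\Sigma(\xi)=\sum_{\substack{\xi'\ne\xi\\q(\xi')\le Y}}q(\xi')^{-k}(1+K\|\xi-\xi'\|)^{-2}.
\]
Fix $q=q(\xi)$ and $q'=q(\xi')$. The differences $\xi-\xi'$ are multiples of $[q,q']^{-k}$, each occurring at most $(q,q')^k$ times. The sum of $(1+K\|\xi-\xi'\|)^{-2}$ over these pairs with $\xi\ne\xi'$ is therefore at most $2(qq')^k/K$. It follows that
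\[
\sum_{\xi\in\Xi}\Sigma(\xi)\le2Q^{k+1}Y/K=2Q^{k+1}Y^{-k}.
\]
Hence at least half of the $\xi\in\Xi$ satisfy $\Sigma(\xi)\ll Y^{-k}\le c^kQ^{-k}$, with an implied constant independent of $c$.

If $c$ is small, these $\xi$ are more than $1/K$ apart, since a closer neighbour in $\Xi$ would force $\Sigma(\xi)\ge\frac14Q^{-k}$. Moreover, when $\alpha$ is within $\frac1{10K}$ of such a $\xi$, we have
\[
|h_W(\alpha)|\ge|g(q(\xi))\Psi(\alpha-\xi)|-O(K\Sigma(\xi))\ge2c_1KQ^{-k}
\]
for some $c_1>0$ independent of $c$. These $\alpha$ form a set of measure $\gg Q^{k+1}/K$. On the other hand, by \eqref{young},
\[
\meas\{|H*\Psi|>c_1KQ^{-k}\}\ll\frac{Y^2Q^{2k}}{K^2}=\Big(\frac QY\Big)^{k-1}\frac{Q^{k+1}}K\le c\,\frac{Q^{k+1}}K.
\]
Fix $c$ sufficiently small and write $t=c_1KQ^{-k}$. We conclude that
\[
\meas\{|S_k*\Psi|\ge t\}\gg K^{\frac1k}t^{-1-\frac1k}\qquad(c_1c^{-k}Y\le t\le c_1K).
\]
The lemma now follows from \eqref{integral} and \eqref{young}.
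\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer} for $s\le1+\frac1k$]
Here $K^\gamma=Y^2$, so the hypothesis does not depend on $s$, and Lemma \ref{meansquare} gives $\|H\|_2\ll Y$. For $1<s\le1+\frac1k$, Lemma \ref{upper} yields
\[
I_s\ll\|h\|_s^s+\|H\|_2^s\ll\cM_s(K).
\]
In particular $I_{s_1}\ll Y^{s_1}$ for $s_1=1+\frac1{2k}$, and H\"older's inequality gives $I_s\ll Y^s$ for $s\le1$.

The lower bound for $s\ge1$ is Lemma \ref{lower}. If $s<1$, write $1=\phi s+(1-\phi)s_1$ with $0<\phi<1$. Then
\[
Y\ll I_1\le I_s^\phi I_{s_1}^{1-\phi}\ll I_s^\phi Y^{1-\phi s},
\]
so that $I_s\gg Y^s$.
\end{proof}

\section{Supercritical Moments}

Above the critical exponent, the lower bound comes from the peak at $\alpha=0$ alone. Separating the terms with $d^k\le K$ in the identity $\mu_k(n)=\sum_{d^k\mid n}\mu(d)$, we see that
\begin{equation}\label{count}
S_k(0;K)=\sum_{d^k\le K}\mu(d)\Big(\frac K{d^k}+O(1)\Big)+O(E(N,K))=\frac K{\zeta(k)}+O\big(K^{\frac1k}+E(N,K)\big).
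\end{equation}

\begin{proof}[Proof of Theorem \ref{transfer} for $s>1+\frac1k$]
Since $\gamma\le1$, the hypothesis and \eqref{count} give $S_k(0;K)\gg K$. For $|\alpha|\le\frac1{10K}$ we have
\[
|S_k(\alpha;K)|\ge\sum_{N-K<n\le N}\mu_k(n)\cos(2\pi(n-N)\alpha)\gg K,
\]
and so $I_s\gg K^{s-1}$.

For $s\ge2$, the upper bound follows from $I_s\le(K+1)^{s-2}I_2\le(K+1)^{s-1}$. For $1+\frac1k<s<2$ we have $Y^2\le K^\gamma$, so Lemma \ref{meansquare} gives $\|H\|_s^s\le\|H\|_2^s\ll K^{\gamma s/2}=K^{s-1}$. Lemma \ref{upper} gives the same bound for $\|h\|_s^s$.
\end{proof}

\section{The Large Divisor Estimate}

We now prove Lemma \ref{key}. Fix $0<\eps<\frac1{10}$. Until that proof is complete, implied constants depend only on $k$ and $\eps$. Let $K=N^\theta$ with $0\le\theta\le\frac12$, and put $\nu=1-\theta$. By a dyadic dissection, it is enough to bound the size of
\[
\cS=\{(d,m)\in\N^2:\ D<d\le2D,\ N-K<d^km\le N\}
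\]
when $K^{1/k}\le D\le N^{1/k}$. Write
\[
D=N^a,\qquad N/D^k=N^b,\qquad\text{so that}\qquad ka+b=1,\qquad ab\le\frac1{4k}.
\]
Each $d$ occurs in at most one point of $\cS$, and each $m$ occurs in $O(1+DK/N)=O(1)$ points. Thus $\#\cS\ll N^{\min\{a,b\}}$, and we may assume that $a,b\ge\eps$. Put
\[
\lambda=\frac{ab}\nu,\qquad L=\lceil N^{\lambda+\eps}\rceil,
\]
and divide $(D,2D]$ into $L$ disjoint intervals of length $D/L$, which we call \emph{cells}. For $U\subseteq[D,2D]$ and a polynomial $F(x,y)$, let
\[
\Omega(U)=\{(x,y)\in\R^2:x\in U,\ N-K\le x^ky\le N\},\quad\cS(U)=\cS\cap\Omega(U),\quad\|F\|_U=\sup_{\Omega(U)}|F|.
\]

The \emph{weight} of $x^iy^j$ is $ia+jb$, and the weight of a nonzero polynomial is the largest weight of its monomials. Weights add under multiplication, and a polynomial of weight $T$ has degree at most $T/\eps$. Let $\Lambda_T$ be the group of integer polynomials of weight at most $T$, and let $n(T)$ be its rank. A comparison of areas shows that
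\begin{equation}\label{rank}
\frac{T^2}{2ab}\le n(T)\le\frac{(T+a+b)^2}{2ab}.
\end{equation}
Evaluating the $n(T)$ monomials in $\Lambda_T$ at $n(T)$ points gives a square matrix. For a cell $I$, let $\cD_T(I)$ be the supremum of the absolute value of its determinant, as the points range over $\Omega(I)$. Any other $\Z$-basis of $\Lambda_T$ gives the same value, and $\cD_0(I)=1$.

Our first lemma is the standard estimate of the approximate determinant method; compare \cite[\S3]{HB12}.

\begin{lemma}\label{det}
There is $T_0=T_0(\eps)$ with the following property. If $T_0\le T\le T_1$ and $N$ is large in terms of $k$, $\eps$ and $T_1$, then $\cD_T(I)<1$ for every cell $I$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $T_1$. Put $n=n(T)$, and let $x_0$ be the left endpoint of $I$. A point of $\Omega(I)$ satisfies $x=x_0(1+u)$ and $x^ky=N(1-v)$, with $0\le u\le N^{-\lambda-\eps}$ and $0\le v\le N^{-\nu}$. Then
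\[
x^iy^j=x_0^i(N/x_0^k)^j\cdot(1+u)^{i-kj}(1-v)^j,
\]
and $x_0^i(N/x_0^k)^j\ll N^{ia+jb}$. Extract these factors from the determinant. In what remains, replace each $(1+u)^{i-kj}$ by a Taylor polynomial of sufficiently large bounded degree; as $u\le N^{-\eps}$, the error can be made smaller than any prescribed power of $N$. By the Cauchy--Binet formula, we are left with a bounded linear combination of $O(1)$ determinants, each formed from $n$ distinct monomials in $u$ and $v$. Hence
\[
\cD_T(I)\ll\prod_{l=1}^nN^{\omega_l-\omega_l'},
\]
where $\omega_l$ and $\omega'_l$ are the $l$th smallest values, with multiplicity, of $ia+jb$ and $i(\lambda+\eps)+j\nu$ over integers $i,j\ge0$.

By \eqref{rank} and its analogue for the second pair of weights,
\[
\omega_l\le\sqrt{2abl},\qquad\omega_l'\ge\sqrt{2(\lambda+\eps)\nu l}-2\ge\sqrt{(2ab+\eps)l}-2.
\]
Thus $\omega_l-\omega'_l\le2-\frac12\eps\sqrt l$. Since $n\ge T^2$, we get $\cD_T(I)\ll N^{-1}$ once $T$ is large in terms of $\eps$.
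\end{proof}

At points of $\cS(I)$ the determinants in Lemma \ref{det} are integers, so they vanish. The matrix of values of the monomials of $\Lambda_{T_0}$ on $\cS(I)$ therefore has rank less than $n(T_0)$. By Cramer's rule, some nonzero $G\in\Lambda_{T_0}$, with coefficients of size at most $N^{O(1)}$, vanishes on $\cS(I)$.

Fix $R$ with $N^\eps\le R\le N$, and call a cell $I$ \emph{rich} if $R\le\#\cS(I)<2R$. For each rich cell, choose an irreducible factor $F_I\in\Z[x,y]$ of $G$ which vanishes at $\gg R$ points of $\cS(I)$. It is primitive and lies in $\Lambda_{T_0}$, and its coefficients are at most $N^{O(1)}$ in size by Lemma \ref{product}. It involves both variables, because each $d$ and each $m$ occurs only $O(1)$ times in $\cS$. For a polynomial $F=F_I$ we use the notation
\begin{equation}\label{data}
\tau=\text{weight of }F,\qquad A=\frac{\tau^2}{ab},\qquad r=\deg_xF,\qquad\ell=\deg_yF,\qquad q=r\ell,
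\end{equation}
and we let $t+1\ge2$ be the number of monomials in $F$. Since $\tau\ge\max\{ra,\ell b\}$, we have $1\le q\le A\ll1$.

The next lemma is the heart of the argument. We evaluate the determinant of Lemma \ref{det} partly at integer zeros of $F$ and partly at arbitrary real points. The divisibility in \eqref{padic} below is that of Heath-Brown's $p$-adic determinant method \cite{HB02}.

\begin{lemma}\label{small}
If $I$ is rich and $F=F_I$, then $\|F\|_I\ll R^{-(1-\eps)A}$.
\end{lemma}

\begin{proof}
Put $n_j=n(j\tau)$ and $\kappa_j=n_j-n_{j-1}$. Let $x^{i_0}y^{j_0}$ be a monomial of weight $\tau$. Then $\kappa_j$ is the number of monomials of weight at most $j\tau$ which are not divisible by $x^{i_0}y^{j_0}$. So for $j\ge1$,
\[
\kappa_j=i_0\frac{j\tau}b+j_0\frac{j\tau}a+O(1)=Aj+O(1),\qquad n_j=\tfrac12Aj^2+O(j).
\]
For an integer $B\ge1$, it follows that
\[
X:=\sum_{j=1}^Bn_{j-1}=\tfrac16AB^3+O(B^2),\qquad Z:=\sum_{j=1}^B\binom{\kappa_j}2=\tfrac16A^2B^3+O(B^2).
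\]
Fix $B$, depending only on $k$ and $\eps$, so large that $B\tau\ge T_0$ and $Z/X\ge(1-\eps)A$.

We first find many zeros of $F$ which are congruent to one another. Let $F_y=\partial F/\partial y$. Since $F$ and $F_y$ are coprime, Lemma \ref{bezout} shows that $\gg R$ points $\bz\in\cS(I)$ have $F(\bz)=0$ and $F_y(\bz)\ne0$. Let $c>0$ be a small constant. Each of these integers $F_y(\bz)$ has size at most $N^{O(1)}$, so it has $O(1)$ prime factors in $(cR,2cR]$. The number of primes in that interval tends to infinity with $N$. Hence one of them, say $p$, satisfies $p\nmid F_y(\bz)$ for at least half of our points. Modulo $p$ there are at most $\ell p$ solutions of $F\equiv0$, $F_y\not\equiv0$. Taking $c$ small enough, we obtain a prime $p\asymp R$ and a set $\cC\subseteq\cS(I)$ with
\[
\#\cC>B(T_0/\eps)^2,
\]
whose points are congruent modulo $p$ and satisfy $F(\bz)=0$ and $p\nmid F_y(\bz)$.

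Now let $1\le j\le B$, and write $\kappa=\kappa_j$ and $n=n_{j-1}$. Since $F$ is primitive, Gauss's lemma shows that $\Lambda_{j\tau}/F\Lambda_{(j-1)\tau}$ is torsion-free. Thus $\Lambda_{j\tau}$ has a $\Z$-basis
\begin{equation}\label{basis}
FM_1,\dots,FM_n,\ G_1,\dots,G_\kappa,
\end{equation}
where $M_1,\dots,M_n$ are the monomials in $\Lambda_{(j-1)\tau}$. No nontrivial integer combination of the $G_i$ vanishes on $\cC$. Indeed, by Lemma \ref{bezout} such a combination would be divisible by $F$, and so would lie in $F\Lambda_{(j-1)\tau}$. We can therefore choose $\bz_1,\dots,\bz_\kappa\in\cC$ with $\det(G_i(\bz_l))\ne0$.

Fix $(x_0,y_0)\in\cC$. By Hensel's lemma there is a power series $\phi\in\Z_p[[z]]$ such that $y=\phi(x-x_0)$ for all $(x,y)\in\cC$. On $\cC$, each $G_i$ is thus a power series over $\Z_p$ in the variable $x-x_0\in p\Z$. When the determinant is expanded by multilinearity, only terms with $\kappa$ distinct powers of this variable survive. It is therefore divisible by $p^{0+1+\dots+(\kappa-1)}$, and so
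\begin{equation}\label{padic}
|\det(G_i(\bz_l))|\ge p^{\binom\kappa2}\gg R^{\binom\kappa2}.
\end{equation}

Evaluate the basis \eqref{basis} at $\bw_1,\dots,\bw_n,\bz_1,\dots,\bz_\kappa$, where the $\bw_l\in\Omega(I)$ are arbitrary. Since $F(\bz_l)=0$, the matrix is block triangular, and hence
\begin{equation}\label{block}
\cD_{j\tau}(I)\ge|\det(G_i(\bz_l))|\cdot\bigg|\det(M_i(\bw_l))\prod_{l=1}^nF(\bw_l)\bigg|.
\end{equation}
Write $\bw_l=(x_l,v_l/x_l^k)$, with $(x_l,v_l)\in I\times[N-K,N]$. After multiplication by a bounded power of $\prod_l(x_l/D)\asymp1$, both $\det(M_i(\bw_l))$ and $\prod_lF(\bw_l)$ become polynomials of bounded degree in these $2n$ variables. We may therefore apply Lemma \ref{product} when taking the supremum in \eqref{block}. With \eqref{padic}, this gives
\[
\cD_{j\tau}(I)\gg R^{\binom{\kappa_j}2}\,\|F\|_I^{n_{j-1}}\,\cD_{(j-1)\tau}(I).
\]
Iterating over $1\le j\le B$ and using Lemma \ref{det}, we arrive at $1>\cD_{B\tau}(I)\gg R^Z\|F\|_I^X$. The lemma follows from our choice of $B$.
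\end{proof}

In contrast, an integer polynomial cannot be small over all of $[D,2D]$. Call a polynomial \emph{separated} if its monomials $x^iy^j$ have distinct values of $i-kj$.

\begin{lemma}\label{large}
There is $c_0=c_0(k,\eps)\in(0,1]$ such that $\|F\|_{[D,2D]}\ge c_0$ for all nonzero $F\in\Lambda_{T_0}$. If $F$ is also separated and has weight $\tau$, then $\|F\|_{[D,2D]}\gg N^\tau$.
\end{lemma}

\begin{proof}
For $e\in\Z$, let $M_e$ be the unique monomial $x^iy^j$ with $i-kj=e$ which is not divisible by $x^ky$. We can write $F=\sum_eM_e(x,y)g_e(x^ky)$, where the $g_e$ are integer polynomials. For $v\in[N-K,N]$ and $1\le z\le2$,
\[
F\big(Dz,v/(Dz)^k\big)=\sum_eM_e(D,v/D^k)g_e(v)z^e.
\]
The exponents $e$ which occur are bounded. By equivalence of norms, $\|F\|_{[D,2D]}\gg|M_e(D,v/D^k)g_e(v)|$ for every $e$ and $v$. Here $D=N^a$ and $v/D^k\asymp N^b$, so $M_e(D,v/D^k)\gg1$. A nonzero $g_e$ has bounded degree and leading coefficient at least $1$ in size, so $|g_e(v)|\gg1$ for some $v\in[N-1,N]$. This proves the first claim. If $F$ is separated, each nonzero $g_e$ is a single term, and a monomial of weight $\tau$ gives the second claim.
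\end{proof}

The rate at which $F_I$ can grow is controlled by its number of monomials. Applying Lemma \ref{turan} to $x\mapsto F(x,v/x^k)$ for each $v\in[N-K,N]$, we see that $F=F_I$ satisfies
\begin{equation}\label{growth}
\|F\|_J\ll(|J|/|U|)^t\|F\|_U
\end{equation}
whenever $J\subseteq[D,2D]$ is an interval and $U\subseteq J$ has positive measure. We must therefore compare $t$ with the exponent $A$ in Lemma \ref{small}.

\begin{lemma}\label{types}
Let $I$ be rich and $F=F_I$. In the notation \eqref{data}, at least one of the following holds:
\begin{enumerate}
\item[(i)] $t\le A$;
\item[(ii)] $F$ is separated, $t\le q+1$, and either $\ell=1$ or $r\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\ell=1$, so $F=P_1(x)y-P_0(x)$. If $P_1$ is not constant, then $P_0$ is nonzero and coprime to $P_1$, since $F$ is irreducible. Their resultant is a nonzero integer of size at most $N^{O(1)}$, and it is divisible by $P_1(d)$ at every integer zero $(d,m)$ of $F$. The divisor bound then leaves only $O(N^{\eps/2})$ zeros in $\cS$, which is a contradiction. So $P_1$ is constant, and the monomials of $F$ are among $y,1,x,\dots,x^r$. Thus (ii) holds. The case $r=1$ is the same with the variables exchanged, the monomials being among $x,1,y,\dots,y^\ell$.

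Now let $r,\ell\ge2$. If $F$ has total degree $2$, then $r=\ell=2$ and $t\le5=q+1$. The possible values $0,1,2,-k,1-k,-2k$ of $i-kj$ are distinct, so (ii) holds again.

In the remaining case we have $\tau\ge2\max\{a,b\}$ and $\tau\ge3\min\{a,b\}$. Let $\Pi$ be the convex hull of the lattice points in the triangle $i,j\ge0$, $ia+jb\le\tau$. Its area is at most $A/2$. It contains $(0,0)$, $(2,0)$, $(0,2)$ and one of $(3,0)$, $(0,3)$, so $(1,1)$ is an interior point. If $\iota\ge1$ is the number of interior lattice points of $\Pi$, then Pick's theorem gives
\[
t+1\le n(\tau)=2\operatorname{area}(\Pi)+2-\iota\le A+1.\qedhere
\]
\end{proof}

Polynomials of the second type will lead to the exponent
\[
\sigma_{r,\ell}=\frac{q+1}q\cdot\frac{ab}\nu-\frac{\max\{ra,\ell b\}}{q(q+1)}\qquad(q=r\ell),
\]
which we estimate now.

\begin{lemma}\label{numerics}
Let $a,b>0$ with $ka+b=1$, and let $\nu=1-\theta$ with $0\le\theta\le\frac12$. Let $r,\ell\in\N$, with $\ell=1$ or $r\le2$. Then both $\lambda=ab/\nu$ and $\sigma_{r,\ell}$ are at most $\rho_k(\theta)$.
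\end{lemma}

\begin{proof}
We always have $\lambda\le1/(4k\nu)$. Put $q_0=\max\{q,2\}$. The hypothesis on $r$ and $\ell$ gives $\max\{r,k\ell\}\ge q_0$. Take $z=ka$ if $r\ge k\ell$, and $z=b$ otherwise. Then $kab=z(1-z)$ and $k\max\{ra,\ell b\}\ge q_0z$. Therefore
\begin{equation}\label{quadratic}
4k\nu\sigma_{r,\ell}\le\frac{q+1}q\cdot4z\Big(1-\frac{q_0\nu}{(q+1)^2}-z\Big)\le\frac{q+1}q\Big(1-\frac{q_0\nu}{(q+1)^2}\Big)^2.
\end{equation}

Suppose first that $\nu\ge\frac34$. If $q\ge3$, then $q_0\nu/(q+1)\ge\frac9{16}$ and
\[
\Big(1-\frac9{16(q+1)}\Big)^2\le1-\frac1{q+1},
\]
so \eqref{quadratic} gives $\sigma_{r,\ell}\le1/(4k\nu)$. If $q\le2$, then $(r,\ell)$ is $(1,1)$, $(2,1)$ or $(1,2)$, and in each case
\[
\frac{(q+1)ab}{\max\{ra,\ell b\}}=(q+1)\min\Big\{\frac br,\frac a\ell\Big\}\le\frac{q+1}{r+k\ell}\le\frac34\le\nu.
\]
This says that $\sigma_{r,\ell}\le\lambda$. The lemma is thus proved for $\theta\le\frac14$.

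When $\nu=\frac12$, the right side of \eqref{quadratic} equals $\frac98$, $\frac{32}{27}$, $\frac{841}{768}$ for $q=1,2,3$, and it is at most $\frac54$ for $q\ge4$. So $\lambda$ and $\sigma_{r,\ell}$ are at most $\frac5{8k}=\rho_k(\frac12)$ at $\theta=\frac12$. For fixed $a,b,r,\ell$ both are convex functions of $\theta$, while $\rho_k$ is linear on $[\frac14,\frac12]$. The remaining range follows.
\end{proof}

We can now count the points in the rich cells.

\begin{lemma}\label{richcount}
For each $R$, the sum of $\#\cS(I)$ over the rich cells $I$ is $O(N^{\rho_k(\theta)+3\eps})$.
\end{lemma}

\begin{proof}
Let $I$ be rich. The function $x\mapsto\|F_I\|_{\{x\}}$ is continuous on $[D,2D]$, and by Lemma \ref{small} it is less than $c_0$ on $I$. Let $J_I$ be the connected component containing $I$ of the set where it is less than $c_0$. By Lemma \ref{large}, $J_I$ is not the whole of $[D,2D]$. Hence, by continuity,
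\begin{equation}\label{level}
\|F_I\|_{J_I}=c_0.
\end{equation}
At each point of $\cS(J_I)$, the value of $F_I$ is an integer of absolute value less than $1$, and so is zero. If $I'\subseteq J_I$ is a rich cell, then $F_I$ and $F_{I'}$ have $\gg R$ common zeros. By Lemma \ref{bezout} we get $F_{I'}=\pm F_I$, and so $J_{I'}=J_I$. Thus, if $\cJ$ is the set of distinct intervals $J_I$, every rich cell is contained in exactly one member of $\cJ$.

We claim that no point $x$ lies in more than three members of $\cJ$. Among the members containing $x$, choose $J_-$ with $J_-\cap[D,x]$ maximal and $J_+$ with $J_+\cap[x,2D]$ maximal under inclusion. Let $J_I$ be any other member containing $x$. If $I$ lay to the left of $x$ it would be contained in $J_-$, and if it lay to the right it would be contained in $J_+$. Neither is possible, so $I$ is the cell containing $x$, and this determines $J_I$. The claim follows, and gives
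\begin{equation}\label{overlap}
\sum_{J\in\cJ}|J|\le3D.
\end{equation}

Fix $J\in\cJ$. Let $U$ be the union of the rich cells contained in $J$, and let $F$ be their common polynomial, up to sign. By \eqref{level}, \eqref{growth} and Lemma \ref{small}, we have $1\ll(|J|/|U|)^tR^{-(1-\eps)A}$. The set $U$ consists of $L|U|/D$ cells, each with fewer than $2R$ points, so
\begin{equation}\label{local}
\#\cS(U)\ll\frac{|J|}D\,LR^{1-(1-\eps)A/t}.
\end{equation}
In case (i) of Lemma \ref{types}, we have $LR^{1-(1-\eps)A/t}\le LR^\eps\ll N^{\lambda+2\eps}$.

In case (ii), we have $A\ge q$ and $t\le q+1$. Apply \eqref{growth} to a single rich cell $I\subseteq U$ inside $[D,2D]$. With Lemmata \ref{large} and \ref{small}, this yields
\[
N^\tau\ll\|F\|_{[D,2D]}\ll L^{q+1}\|F\|_I\ll L^{q+1}R^{-(1-\eps)q}.
\]
Since $\tau\ge\max\{ra,\ell b\}$, it follows that
\[
LR^{1-(1-\eps)A/t}\le LR^\eps R^{\frac{1-\eps}{q+1}}\ll R^\eps L^{\frac{q+1}q}N^{-\frac\tau{q(q+1)}}\ll N^{\sigma_{r,\ell}+3\eps}.
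\]
In both cases, \eqref{local} and Lemma \ref{numerics} give $\#\cS(U)\ll N^{\rho_k(\theta)+3\eps}|J|/D$. We finish by summing over $J$ and using \eqref{overlap}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
The cells with fewer than $N^\eps$ points contribute at most $LN^\eps\ll N^{\rho_k(\theta)+2\eps}$ to $\#\cS$. Every other cell is rich for one of the $O(\log N)$ values $R=2^jN^\eps\le N$. Applying Lemma \ref{richcount} and summing over the $O(\log N)$ values $D=2^jK^{1/k}\le N^{1/k}$, we obtain $E(N,K)\ll N^{\rho_k(\theta)+4\eps}$. This suffices, as $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gaps}]
Insert Lemma \ref{key} into \eqref{count}, and note that $\theta/k\le\frac1{4k(1-\theta)}$. For small $\eps$, the main term dominates when $4k\theta(1-\theta)>1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{critical}]
The exponent in each theorem is the smaller root $\vartheta$ of $4k\gamma\vartheta(1-\vartheta)=1$. Since $\gamma\ge\frac2{k+1}\ge\frac4{3k}$, we have $\vartheta\le\frac14$. Fix a small $\eps>0$. By Theorem \ref{transfer}, it is enough to find $\eta>0$ such that
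\begin{equation}\label{goal}
E(N,N^\theta)\le N^{\gamma\theta-\eta}\qquad(\vartheta+\eps\le\theta\le1).
\end{equation}

For $\vartheta<\theta\le\frac14$ we have $\rho_k(\theta)<\gamma\theta$ by the definition of $\vartheta$. For $\frac14<\theta\le\frac12$ we have $\rho_k(\theta)<\frac{4\theta}{3k}\le\gamma\theta$. By continuity and Lemma \ref{key}, \eqref{goal} holds on $[\vartheta+\eps,\frac12]$.

If $\frac12\le\theta\le\frac12+\frac1{30k}$, cover $(N-K,N]$ by $O(N^{1/(30k)})$ intervals $(N'-\sqrt{N'},N']$ with $N/2\le N'\le N$, and apply Lemma \ref{key} to each. This gives \eqref{goal}, because $\frac5{8k}+\frac1{30k}<\frac2{3k}\le\gamma\theta$.

For larger $\theta$ an elementary bound is enough. Let $D_0=\max\{K^{1/k},N^{1/(k+1)}\}$. At most $D_0$ of the pairs counted by $E(N,K)$ have $d\le D_0$. The others have $m\le N/D_0^k$, and each $m$ gives at most $1+(K/N)(N/m)^{1/k}$ values of $d$. Hence
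\[
E(N,K)\ll D_0+ND_0^{-k}+KD_0^{1-k}\ll K^{\frac1k}+N^{\frac1{k+1}}.
\]
Since $\gamma\ge\frac2{k+1}>\frac1k$, this proves \eqref{goal} for $\frac12+\frac1{30k}\le\theta\le1$.
\end{proof}

We close by describing what remains open. By Theorem \ref{transfer}, the conjectural bound $E(N,K)\ll N^\eps K^{1/k}$ would give $\theta_{k,s}=0$ for all $k$ and $s$. Already the case $k=s=2$ implies that gaps between squarefree numbers are $O(N^\eps)$, which is known under the $abc$ conjecture \cite{Gra} but not unconditionally. For $\theta\le\frac14$, the bound in Lemma \ref{key} is, up to $N^\eps$, just the number of cells when $D=N^{1/(2k)}$. A finer study of the auxiliary curves therefore cannot improve Theorem \ref{main}. To go further along these lines, one would have to use longer cells or show that most cells are empty.

\end{document}
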